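\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\Pb{{\mathbb P}}
\let\al\alpha
\let\bt\beta
\let\gm\gamma
\let\dl\delta
\let\eps\varepsilon
\let\la\lambda
\let\si\sigma
\let\mc\mathcal
\let\le\leqslant
\let\ge\geqslant
\def\bb{{\boldsymbol b}}

\begin{document}

\title[Poisson statistics for the XXZ chain with impurities]
{Poisson level statistics for the XXZ chain\\ with random integrable impurities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the periodic spin-$1/2$ XXZ chain with anisotropy $\Delta>1$, in which a positive fraction of the sites carry independent random evaluation parameters. The Hamiltonian lies in the Bethe algebra and couples at most three consecutive spins. We restrict it to a weight subspace with a small positive density of reversed spins. We show that in the thermodynamic limit the ratios of any number of consecutive gaps of the spectrum are distributed as for a Poisson process.

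This proves the many-body Berry--Tabor conjecture, in its gap ratio form, for an interacting integrable Hamiltonian of finite range. The impurities may be arbitrarily weak and dilute.
\end{abstract}

\maketitle

\section{Introduction}

The Bethe ansatz turns the eigenvalue problem for an integrable spin chain into a problem of algebraic geometry. For the XXX chain this was made exact by Mukhin, Tarasov and Varchenko \cite{MTV}: the joint spectrum of the transfer-matrices is a fiber of a discrete Wronski map, and it is simple for suitable evaluation parameters. Such a description lists the eigenvalues. It does not say how the exponentially many eigenvalues of the Hamiltonian are arranged on the real line.

The expected answer goes back to Berry and Tabor \cite{BT}. After the symmetries are resolved, the eigenvalues of a generic integrable system should look locally like independent random points. For Bethe ansatz models this was observed numerically in \cite{PZ}. The Poisson value $2\log2-1$ of the mean ratio of consecutive gaps \cite{OH} has become a standard test of integrability.

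In this paper, we prove the prediction for the XXZ chain with random integrable impurities studied by Essler, van den Berg and Gritsev \cite{EBG}, a variant of the models of Kl\"umper and Zvyagin \cite{KZ}. The length of the chain and the number of reversed spins tend to infinity proportionally. We find the limiting joint distribution of the ratios of any number of consecutive gaps, see Theorem \ref{main}. We need the anisotropy to be greater than one and the density of reversed spins to be below a positive constant. The chain without impurities, the isotropic chain, and densities near $1/2$ are not covered.

Earlier theorems concern other kinds of systems. For a fixed number of degrees of freedom, Poisson pair correlation is known for certain flat tori and boxes, see \cite{Sa, EMM, KMW}. For many-body systems, Poisson statistics is known for the energies of classical random spin systems \cite{BCMN, BK}. The closest result is that of De Roeck and Hannani \cite{DH} on the localized phase of the quantum sun model, where spins are attached to a common core by exponentially decaying couplings. We know of no earlier proof for an interacting integrable chain of finite range.

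The proof compares the velocities with which the eigenvalues move when the evaluation parameters change. The velocities of an eigenvalue are the values of one rational function, whose poles record the Bethe roots. We show that neighboring eigenvalues have almost orthogonal velocities in a suitable metric. An exponentially small change of the parameters then moves these eigenvalues almost independently across many gaps, and it hardly changes the law of the parameters. That independent displacements produce Poisson statistics is an idea of Dobrushin \cite{D}.

In Section \ref{sec model}, we define the model and state the main result. In Section \ref{sec BA}, we construct eigenvectors from string configurations. This part adapts the classical string picture \cite{B, Tk} and the counting and lifting arguments of Kuniba and Nakanishi \cite{KN}. For recent work on the string hypothesis itself see \cite{SH}, which is not used here. In Section \ref{sec vel}, we introduce the velocity functions and show that they separate the eigenvalues. In Section \ref{sec Four}, we study their Fourier coefficients. Section \ref{sec Gauss} contains a lemma on Gaussian displacements. Theorem \ref{main} is proved in Section \ref{sec proof}.

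\section{XXZ chain with impurities}
\label{sec model}

\subsection{Transfer-matrix and Hamiltonian}

Fix $\eta>0$ and set $\Delta=\cosh\eta$, $q=e^{-\eta}$. Let $v_1,v_2$ be the standard basis of $\C^2$. Let $\check R(u)$ be the operator on $\C^2\otimes\C^2$ which fixes $v_1\otimes v_1$ and $v_2\otimes v_2$ and acts on the span of $v_1\otimes v_2$, $v_2\otimes v_1$ by the matrix
\[
\frac1{\sin(u/2+i\eta)}
\begin{pmatrix}\sin(i\eta)&\sin(u/2)\\ \sin(u/2)&\sin(i\eta)\end{pmatrix}.
\]
For real $u$ it is unitary, with inverse $\check R(-u)$. In terms of the Pauli matrices,
\[
\mathsf h:=2i\sinh\eta\;\check R'(0)=\tfrac12\bigl(\si^x\otimes\si^x+\si^y\otimes\si^y+\Delta(\si^z\otimes\si^z-1)\bigr).
\]
Let $R(u)=P\check R(u)$, where $P$ is the flip. For real $b_1,\dots,b_n$, the transfer-matrices
\[
T(u)=\operatorname{tr}_0R_{0,n}(u-b_n)\cdots R_{0,1}(u-b_1)
\]
act on $(\C^2)^{\otimes n}$ and commute. They generate the Bethe algebra of the chain.

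Let $J\subset\Z/n$ be a set of sites, no two of which are adjacent. We call these sites impurities. We set $b_k=0$ for $k\notin J$ and write $\bb=(b_k)_{k\in J}$. The Hamiltonian is $H(\bb)=2i\sinh\eta\;T(0)^{-1}T'(0)$. Since $R(0)=P$, we have
\[
H(\bb)=\!\sum_{j,\,j+1\notin J}\!\mathsf h_{j,j+1}+\sum_{k\in J}\check R_{k-1,k}(b_k)
\Bigl(2i\sinh\eta\;\check R'_{k-1,k}(-b_k)+\mathsf h_{k,k+1}\check R_{k-1,k}(-b_k)\Bigr).
\]
Every term is self-adjoint and acts on at most three consecutive sites. The operator $H(0)$ is the usual XXZ Hamiltonian. If $J$ is the set of even sites, then $H(\bb)$ is the Hamiltonian of \cite{EBG} in the regime $\Delta>1$.

\subsection{Main result}

Let $V_m\subset(\C^2)^{\otimes n}$ be the weight subspace spanned by the basis vectors with $m$ factors $v_2$. It is preserved by $H(\bb)$ and has dimension $D=\binom nm$.

Let $\Sigma_r$ be the simplex $\{s\in\R_{\ge0}^r\mid s_1+\dots+s_r=1\}$ with the uniform probability measure $ds$. This measure is the law of $r$ consecutive gaps of a Poisson process divided by their sum. For a function $\varphi$ on $\Sigma_r$ and a multiset $\mathbf E=\{E_1\le\dots\le E_d\}$, set
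\[
\langle\varphi\rangle_{\mathbf E}=\frac1d\sum_{i=1}^{d-r}
\varphi\Bigl(\frac{E_{i+1}-E_i}{E_{i+r}-E_i},\dots,\frac{E_{i+r}-E_{i+r-1}}{E_{i+r}-E_i}\Bigr).
\]
The terms with $E_{i+r}=E_i$ are omitted.

\begin{thm}
\label{main}
For any $\Delta>1$, $\la>0$ and $0<\kappa\le1/2$ there is $\rho_0>0$ with the following property. Let $n\to\infty$, $m/n\to\rho\in(0,\rho_0)$, and $|J|\ge\kappa n$. Let $b_k$, $k\in J$, be independent and uniformly distributed on $[-\la,\la]$. Let $\mathbf E$ be the spectrum of $H(\bb)$ on $V_m$, counted with multiplicities. Then for every $r\ge2$ and every continuous function $\varphi$ on $\Sigma_r$,
\[
\langle\varphi\rangle_{\mathbf E}\,\longrightarrow\,\int_{\Sigma_r}\varphi\,ds\qquad\text{in probability.}
\]
\end{thm}

The proof is given in Section \ref{sec proof}.

\begin{cor}
Let $s_i=E_{i+1}-E_i$. Under the same assumptions, the following limits hold in probability.
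\begin{enumerate}
\item[(i)] The empirical distribution of the ratios $\min(s_i,s_{i+1})/\max(s_i,s_{i+1})$ tends to the distribution with density $2/(1+x)^2$ on $[0,1]$. Their mean tends to $2\log2-1$.
\item[(ii)] For $0\le x<r$, the fraction of $i$ such that $s_i>x\,(s_i+\dots+s_{i+r-1})/r$ tends to $(1-x/r)^{r-1}$. Letting $r\to\infty$ gives the law $e^{-x}dx$ for the gaps measured in units of the local mean gap. \qed
\end{enumerate}
\end{cor}

\begin{rem}
Gaps are compared here with neighboring gaps. We do not prove that the local mean gap is given by a smooth density of states.
\end{rem}

\subsection{Conventions}

The letters $c,C$, with or without indices, denote positive constants which depend only on $\Delta,\la,\kappa$. In particular, they do not depend on $\rho$ or $\rho_0$. Constants without indices may change from line to line. We decrease $\rho_0$ finitely many times, and we take $n$ large depending on all parameters, including $\rho$. Since $e^m\le D\le(en/m)^m$, any given inequality of the form $C^mD^C\le e^{cn}$ may be assumed.

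We set $\Omega=[-\la,\la]^J$ and use the maximum norm on $\R^J$.

\section{Bethe ansatz}
\label{sec BA}

\subsection{Bethe ansatz equations}

For $s\in\Z$, let $e_s(u)=\sin\frac{u+is\eta}2\big/\sin\frac{u-is\eta}2$. For $s\ge1$, let
\[
p_s(u)=\frac{\sinh s\eta}{\cosh s\eta-\cos u}=\sum_{\nu\in\Z}q^{s|\nu|}e^{i\nu u},
\qquad\theta_s(u)=\int_0^up_s(v)\,dv,
\]
and set $\theta_0=0$. Then $e_s=-e^{-i\theta_s}$ for $s\ge1$. Uniformly in $s$, we have $p_s\ge c$ on $\R$ and $|p_s|\le C$ in the strip $|\operatorname{Im}u|<\eta/2$.

The Bethe ansatz equations for $u_1,\dots,u_m\in\C/2\pi\Z$ are
\begin{equation}
\label{BAE}
F_j:=\prod_{l\ne j}e_2(u_j-u_l)\,\prod_{k=1}^ne_1(u_j-b_k)^{-1}=1,\qquad j=1,\dots,m.
\end{equation}
A solution is called admissible if the $u_j$ are distinct and none of the sines occurring in \eqref{BAE} vanishes. It is called simple if $\det(\partial F_j/\partial u_l)\ne0$. Set $Q(u)=\prod_j\sin\frac{u-u_j}2$ and $B(u)=\prod_{k=1}^n\sin\frac{u-b_k}2$.

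\begin{thm}[\cite{K, KBI}]
\label{ABA}
For every simple admissible solution of \eqref{BAE}, the transfer-matrices have a nonzero common eigenvector in $V_m$. Its eigenvalue $t(u)$ is given by
\begin{equation}
\label{TQ}
t(u)\,Q(u+i\eta)=Q(u-i\eta)+\frac{B(u)}{B(u+2i\eta)}\,Q(u+3i\eta).
\end{equation}
\end{thm}

The eigenvector is the Bethe vector. It is nonzero by the Gaudin--Korepin formula, which expresses its pairing with the dual Bethe vector as a nonzero multiple of $\det(\partial F_j/\partial u_l)$. Since $B$ has a multiple zero at $0$, the corresponding eigenvalue of
\[
\widetilde H(\bb)=-H(\bb)/(2\sinh\eta)
\]
equals $\sum_jp_1(u_j)$. The measure $ds$ is symmetric, so it is enough to prove Theorem \ref{main} for $\widetilde H$.

\begin{lem}
\label{Wr}
Different sets $\{u_1,\dots,u_m\}$ give different functions $t(u)$.
\end{lem}

\begin{proof}
Let $Q,\tilde Q$ satisfy \eqref{TQ} with the same $t$. Consider the discrete Wronskian $W(u)=Q(u+i\eta)\tilde Q(u-i\eta)-Q(u-i\eta)\tilde Q(u+i\eta)$. By \eqref{TQ}, the function $W/B$ is $2i\eta$-periodic. It tends to zero as $\operatorname{Im}u\to+\infty$ because $2m<n$. Hence $W=0$. Then $Q/\tilde Q$ is $2i\eta$-periodic and has a finite limit, so it is constant.
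\end{proof}

\subsection{String configurations}

A string of length $s$ with center $x$ is the set of points $x+i\eta(s+1-2j)$, $j=1,\dots,s$. We will use the identity
\begin{equation}
\label{fuse}
\prod_{j=1}^se_l\bigl(x+i\eta(s+1-2j)\bigr)=\prod_{j=1}^se_{l+s+1-2j}(x).
\end{equation}
The right-hand side equals $e_s(x)$ for $l=1$ and $e_{s+1}(x)\,e_{s-1}(x)$ for $l=2$.

A content is a sequence of nonnegative integers $(m_s)_{s\ge1}$ with $\sum_ssm_s=m$. Fix a content and take $m_s$ strings of length $s$ for every $s$. We label the strings by Greek letters, and denote the length of $\al$ by $s_\al$ and its center by $x_\al\in\R$. Set
\begin{gather*}
\Theta_{s,t}=\sum_{j=1}^{\min(s,t)}\bigl(\theta_{|s-t|+2j-2}+\theta_{|s-t|+2j}\bigr),\\
Z_s(u)=\pi(n+m_s-1)+\sum_{k=1}^n\theta_s(u-b_k)-\sum_\bt\Theta_{s,s_\bt}(u-x_\bt),\\
P_s=n-2\sum_t\min(s,t)\,m_t,\qquad N_s=P_s+m_s.
\end{gather*}
We have $Z_s(u+2\pi)=Z_s(u)+2\pi N_s$. Since $0<\Theta'_{s,t}\le Ct$ and $m/n$ is small, $cn\le Z_s'\le Cn$ on $\R$. The Bethe--Takahashi equations are
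\begin{equation}
\label{BTE}
Z_{s_\al}(x_\al)=2\pi I_\al,\qquad I_\al\in\Z.
\end{equation}
The Jacobi matrix of the left-hand sides is the symmetric matrix
\[
G_{\al\bt}=\dl_{\al\bt}\,Z'_{s_\al}(x_\al)+\Theta'_{s_\al,s_\bt}(x_\al-x_\bt).
\]
The row sums of the second summand are at most $Cm$. Hence $G\ge cn$ everywhere, and for every vector $v$,
\begin{equation}
\label{Ginv}
\|G^{-1}v\|_\infty\le\frac Cn\|v\|_\infty,\qquad
(G^{-1}v)_\al=\frac{v_\al+O(m\|v\|_\infty/n)}{Z'_{s_\al}(x_\al)}.
\end{equation}
Therefore \eqref{BTE} has a unique real solution for every $I=(I_\al)$ and every $\bb\in\R^J$. The solution is smooth in $\bb$, its partial derivatives of orders one and two are bounded by $n^C$, and
\begin{equation}
\label{dx}
\frac{\partial x_\al}{\partial b_k}=\sum_\bt(G^{-1})_{\al\bt}\;p_{s_\bt}(b_k-x_\bt).
\end{equation}

Replacing $x_\bt$ by $x_\bt+2\pi$ adds $\dl_{\al\bt}N_{s_\al}+2\min(s_\al,s_\bt)-\dl_{s_\al,s_\bt}$ to each $I_\al$. A \emph{configuration} is a content together with a vector $I$ such that, for each $s$, the numbers $I_\al$ with $s_\al=s$ are distinct modulo $N_s$. The vector $I$ is considered up to the shifts above and up to permutations of strings of equal length. The set of configurations does not depend on $\bb$. A configuration defines subsets
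\[
S_s=\{I_\al\mid s_\al=s\}\subset\Z/N_s
\]
up to rotation. For given $\bb$, it defines centers $x_\al\in\R/2\pi\Z$. Centers of strings of equal length are at least $c/n$ apart.

\begin{lem}
\label{rigid}
The following holds for every sufficiently small constant $c_0$. If $a\ne a'$ are configurations, then for any $\bb$ one of them has a string whose center is at distance at least $c_0/n$ from the centers of all strings of the same length of the other.
\end{lem}

\begin{proof}
Otherwise there is a length preserving bijection between the strings which moves the centers by less than $c_0/n$. For suitable lifts to $\R$, the left-hand sides of \eqref{BTE} for $a$ and $a'$ differ by at most $Cc_0<2\pi$. Hence $a=a'$.
\end{proof}

\subsection{Number of configurations}

\begin{lem}[cf.~\cite{KN}]
\label{count}
The number of configurations of content $(m_s)$ equals
\begin{equation}
\label{num}
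\frac n{n-2m}\,\prod_s\binom{P_s+m_s-1}{m_s}.
\end{equation}
If such a configuration is chosen uniformly, then each $S_s$ is, up to rotation, a uniform $m_s$-element subset of\/ $\Z/N_s$. The total number of configurations is $D$.
\end{lem}

\begin{proof}
Let $s_1<\dots<s_g$ be the lengths which occur. Mark one string of each of these lengths. By shifting the unmarked centers, we bring the differences between the numbers $I_\bt$ and the marked number of the same length $s$ into $\{1,\dots,N_s-1\}$. These differences form an arbitrary subset with $m_s-1$ elements.

The shifts preserving the differences move all centers of a given length together. They change the marked numbers by the column lattice of the $g\times g$ matrix $A_{st}=\dl_{st}P_s+2\min(s,t)m_t$. Thus every choice of the sets of differences accounts for $|\det A|$ marked configurations. This gives the statement on $S_s$, and shows that the number of configurations is $|\det A|\prod_{m_s>0}m_s^{-1}\binom{N_s-1}{m_s-1}$.

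All row sums of $A$ equal $n$. Replace the last column by the sum of all columns, and subtract from each row the preceding one. We get $\det A=nP_{s_1}\cdots P_{s_{g-1}}$. Since $P_{s_g}=n-2m$, this proves \eqref{num}.

Bethe's identity \cite{B}, see also \cite[Section 1.1]{KN}, says that for $2m\le L$,
\[
\sum_{(m_s)}\prod_s\binom{L-2\sum_t\min(s,t)m_t+m_s}{m_s}=\binom Lm-\binom L{m-1}.
\]
For $L=n-1$ the right-hand side is $D(n-2m)/n$. This gives the last statement.
\end{proof}

We call a configuration \emph{good} if
\begin{enumerate}
\item[(G1)] $m_1\ge m/2$;
\item[(G2)] $\bigl|\,|S_s\cap U|-m_s|U|/N_s\bigr|\le n^{2/3}$ for all $s$ and all arcs $U\subset\Z/N_s$;
\item[(G3)] $|S_1\cap(S_1+d)|\le2m_1^2/N_1$ for all nonzero $d\in\Z/N_1$.
\end{enumerate}

\begin{lem}
\label{good}
All but $o(D)$ configurations are good.
\end{lem}

\begin{proof}
If (G1) fails, the number $M$ of strings is at most $3m/4$. The number \eqref{num} is at most $2n^M/\prod_sm_s!$, and the sum of $M!/\prod_sm_s!$ over all contents is $2^{m-1}$. Hence (G1) fails for at most $C^m(n/m)^{3m/4}=o(D)$ configurations.

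A uniform $m_s$-element subset of $\Z/N_s$ is obtained by including the points independently with probability $m_s/N_s$ and conditioning on an event of probability at least $1/(N_s+1)$. For independent points, each inequality in (G2) and (G3) fails with probability at most $2\exp(-cn^{1/3})$, by the bounded differences inequality. For (G3) we use that $m_1^2/N_1\ge\rho^2n/5$. It remains to apply Lemma \ref{count} and the union bound.
\end{proof}

\begin{lem}
\label{prod}
For a good configuration, any $\bb$, any $s$ and any $x\in\R$, we have $\prod_\bt|\sin\frac{x-x_\bt}2|\ge C^{-m}$. Here the product is over all strings of length $s$ except one whose center is nearest to $x$.
\end{lem}

\begin{proof}
By (G2), at most $Cmd+2n^{2/3}$ of these centers lie within distance $d$ of $x$. So the $j$-th nearest center is at distance at least $cj/m$ if $j\ge4n^{2/3}$. It is at distance at least $c/n$ if $j\ge2$. The product is at least $(c/n)^{4n^{2/3}}\prod_{j=1}^m(cj/m)\ge C^{-m}$.
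\end{proof}

\subsection{Eigenvectors associated with configurations}

Set $\tau=\Delta^{-n/10}$. For a configuration $a$, let
\[
E_a(\bb)=\sum_\al p_{s_\al}(x_\al).
\]
Consider the condition
\begin{equation}
\label{apart}
\Bigl|\sin\frac{x_\al-x_\bt}2\Bigr|\ge\tau,\qquad\Bigl|\sin\frac{x_\al-b_k}2\Bigr|\ge\tau
\qquad\text{for all }\al\ne\bt,\ \ k=1,\dots,n.
\end{equation}

\begin{prop}
\label{lift}
Let $\bb\in\R^J$. To every good configuration $a$ satisfying \eqref{apart} one can assign an eigenvector of $\widetilde H(\bb)$ in $V_m$ whose eigenvalue differs from $E_a(\bb)$ by at most $\tau$. These eigenvectors are linearly independent.
\end{prop}

\begin{proof}
We look for a solution of \eqref{BAE} in the form
\[
u_{\al,1}=x_\al+y_\al+i\eta(s_\al-1),\qquad u_{\al,j+1}=u_{\al,j}-2i\eta-\eps_{\al,j},\quad1\le j<s_\al,
\]
with $(y,\eps)$ in the polydisc $|y_\al|\le\tau^2$, $|\eps_{\al,j}|\le\tau^4$. For a string $\al$ of length $s$, set
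\[
\Phi_\al=F_{\al,1}\cdots F_{\al,s},\qquad
\Psi_{\al,j}=\begin{cases}\eps_{\al,j}\,F_{\al,1}\cdots F_{\al,j},&j\le s/2,\\
\eps_{\al,j}\,(F_{\al,j+1}\cdots F_{\al,s})^{-1},&s/2<j<s.\end{cases}
\]
Cancel factors using $e_2(u)e_2(-u)=1$. No factor internal to $\al$ remains in $\Phi_\al$. In $\Psi_{\al,j}$ the only internal factor singular at $\eps=0$ is $e_2(2i\eta+\eps_{\al,j})$, and its pole is cancelled by $\eps_{\al,j}$. There are $O(n^2)$ other sines. By \eqref{apart}, each has modulus at least $\tau$ at the center of the polydisc, and has logarithmic derivative $O(1/\tau)$ on the polydisc. Hence $\Phi_\al$ and $\Psi_{\al,j}$ are holomorphic and nonvanishing on the polydisc, and are constant there up to a factor $1+O(n^2\tau)$.

We estimate $\Psi_{\al,j}$ at the center for $j\le s/2$. The other case is symmetric. Each of the first $j$ points of the string has the form $u=x_\al+i\eta h$ with $h\ge1$. We have
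\[
|e_1(u-b_k)|^2\ge\frac{\cosh(h+1)\eta+1}{\cosh(h-1)\eta+1}\ge\Delta^2.
\]
By \eqref{fuse}, a string $\bt\ne\al$ contributes $e_{s_\bt+1}(u-x_\bt)\,e_{s_\bt-1}(u-x_\bt)$. For real $x$ and $l\ge0$, the modulus of $e_l(x+i\eta h)$ is at most $C^l$ if $l\ne h$, and at most $C^l/|\sin(x/2)|$ if $l=h$. So small denominators come only from the two lengths $s_\bt=h\pm1$. By Lemma \ref{prod} and \eqref{apart}, all strings $\bt\ne\al$ together contribute at most $C^m\tau^{-2}$. The nonsingular internal factors contribute at most $C^m$. Therefore, on the polydisc,
\[
|\Psi_{\al,j}|\le(C^m\tau^{-2}\Delta^{-n})^j\le\tau^5.
\]

At $\eps=0$, formula \eqref{fuse} shows that $\Phi_\al$ is $\exp(iZ_{s_\al}(x_\al))$ with all centers $x$ replaced by $x+y$. Thus $-i\log\Phi_\al=(Gy)_\al+O(n^3\tau^3)$. Consider the holomorphic map
\[
\Xi:(y,\eps)\mapsto(y+iG^{-1}\log\Phi,\ \Psi).
\]
It sends the polydisc into the concentric polydisc ten times smaller. By the Cauchy estimates, it is a contraction of the polydisc of half the size. So $\Xi$ has a fixed point, at which $1-d\,\Xi$ is invertible.

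At the fixed point all $\eps_{\al,j}=\Psi_{\al,j}$ are nonzero, and all $\Phi_\al=1$. It follows that all $F_{\al,j}=1$ and that the solution is admissible. At this point the differentials of the $m$ components of $\mathrm{id}-\Xi$ are linear combinations of the $m$ differentials $dF_{\al,j}$. Hence the solution is simple, and Theorem \ref{ABA} applies.

For $\eps=0$ we have $\sum_jp_1(u_{\al,j})=p_{s_\al}(x_\al+y_\al)$ by \eqref{fuse}. By \eqref{apart} with $b_k=0$, we have $|p_1'(u_{\al,j})|\le C\tau^{-2}$ on the polydisc. So the eigenvalue is $E_a(\bb)+O(n^2\tau^2)$.

Finally, by \eqref{apart} the set $\{u_{\al,j}\}$ determines the lengths of the strings, and determines their centers up to $O(\tau^2)$. By Lemma \ref{rigid} it determines $a$. Linear independence now follows from Lemma \ref{Wr}.
\end{proof}

\section{Velocity functions}
\label{sec vel}

\subsection{Definition}

Let $\mc H$ be the real Banach space of bounded $2\pi$-periodic holomorphic functions in the strip $|\operatorname{Im}u|<\eta/2$ which are real on $\R$. Denote the supremum norm by $\|\cdot\|$. For a configuration $a$ and $\bb\in\R^J$, define the weights and the \emph{velocity function} by
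\[
w_\al=\sum_\bt(G^{-1})_{\al\bt}\;p'_{s_\bt}(x_\bt),\qquad g_a(u)=\sum_\al w_\al\,p_{s_\al}(u-x_\al).
\]
We have $|w_\al|\le C/n$ and $\|g_a\|\le1/2$. Formula \eqref{dx} gives
\begin{equation}
\label{grad}
\partial E_a/\partial b_k=g_a(b_k),\qquad k\in J.
\end{equation}
For a string of length one,
\begin{equation}
\label{V}
w_\al=\frac{W(x_\al)}{Z_1'(x_\al)},\qquad
W(u)=p_1'(u)-\sum_\bt w_\bt\,\Theta'_{1,s_\bt}(u-x_\bt)=p_1'(u)+O(m/n).
\end{equation}
In particular, $|W|\ge c$ on $[\pi/3,2\pi/3]$.

\subsection{Recovering a function from its values at the impurities}

Write $|g|_\bb=\max_{k\in J}|g(b_k)|$. Let $\ell=\min(\la,\eta/20,1)$. We call $\bb$ \emph{spread} if some $8m+1$ of its coordinates lie in $[-\ell,\ell]$ and are at least $\ell/(100m)$ apart. Let $\Omega_0$ be the set of $\bb\in\Omega$ such that all points within distance $n^{-2}$ of $\bb$ are spread.

We have $\Pb(\Omega_0)\to1$. Indeed, cut $[0,\ell/2]$ into $40m$ equal intervals. A given interval contains no coordinate of $\bb$ with probability at most $e^{-cn/m}\le1/4$. By the bounded differences inequality, at least half of the intervals are occupied with probability tending to one. Take one coordinate from every second occupied interval.

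If $j+1$ nodes on $[-\ell,\ell]$ are at least $c/j$ apart, then the product of the distances from one node to the others is at least $(c/j)^j\,j!\,2^{-j}\ge C^{-j}$. Hence the Lagrange basis polynomials are bounded by $C^j$ on the unit disc. The same holds for the images of the nodes under $u\mapsto e^{iu}$.

\begin{lem}
\label{sample}
Let $\bb$ be spread and $1\le L\le cm$. Then for $g\in\mc H$,
\[
\max_\R|g|\le e^{CL}|g|_\bb+e^{-L}\|g\|.
\]
\end{lem}

\begin{proof}
Let $\|g\|=1$ and $1\le j\le8m$. Interpolate $g$ at $j+1$ coordinates of $\bb$ in $[-\ell,\ell]$ which are $c/j$ apart. The Cauchy estimate for the remainder gives $|g|\le C^j|g|_\bb+5^{-j}$ on $[-\ell,\ell]$. If $C^j|g|_\bb\le5^{-j}$, then by the two constants theorem and periodicity $\max_\R|g|\le(2\cdot5^{-j})^c$. Otherwise $\max_\R|g|\le1\le(5C)^j|g|_\bb$. Take for $j$ a sufficiently large multiple of $\lceil L\rceil$.
\end{proof}

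\begin{lem}
\label{pole}
Let $\bb$ be spread. Let $\Gamma$ be the union of the sets of strings of at most two good configurations, and let
\[
f(u)=\sum_{\gm\in\Gamma}\bigl(A_\gm\,p_{s_\gm}(u-x_\gm)+B_\gm\,p'_{s_\gm}(u-x_\gm)\bigr).
\]
Assume that the center of $\al\in\Gamma$ is at distance at least $c_0/n$ from the centers of the other strings of the same length in $\Gamma$. Then $|f|_\bb\ge C^{-m}|B_\al|$. If all $B_\gm$ vanish, then $|f|_\bb\ge C^{-m}|A_\al|$.
\end{lem}

\begin{proof}
Set $z=e^{iu}$ and $\zeta_\gm=q^{s_\gm}e^{ix_\gm}$. Then
\[
p_{s_\gm}(u-x_\gm)=\frac{(1-|\zeta_\gm|^2)\,z}{(z-\zeta_\gm)(1-\bar\zeta_\gm z)}.
\]
Let $l=2$ for the first claim and $l=1$ for the second. The function $\tilde f(z)=f\prod_\gm(z-\zeta_\gm)^l(1-\bar\zeta_\gm z)^l$ is a polynomial of degree at most $8m$. By Lagrange interpolation, $|\tilde f(\zeta_\al)|\le C^m|f|_\bb$. On the other hand, $|\tilde f(\zeta_\al)|$ equals $|B_\al|$, respectively $|A_\al|$, multiplied by the $l$-th power of
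\[
|\zeta_\al|\,\prod_{\gm\ne\al}|\zeta_\al-\zeta_\gm|\,\prod_\gm|1-\bar\zeta_\gm\zeta_\al|.
\]
If $s_\gm\ne s_\al$, then $|\zeta_\al-\zeta_\gm|\ge(1-q)q^{s_\gm}$. If $s_\gm=s_\al$, then $|\zeta_\al-\zeta_\gm|=2q^{s_\gm}|\sin\frac{x_\al-x_\gm}2|$. We apply Lemma \ref{prod} to each configuration. An omitted nearest string is either $\al$ itself or has center at distance at least $c_0/n$ from $x_\al$. Since $\sum_\gm s_\gm\le2m$, the displayed product is at least $C^{-m}$.
\end{proof}

\subsection{An averaging lemma}

The next lemma is an elementary estimate of Wegner type.

\begin{lem}
\label{Weg}
Let $f$ be a real function on $\R^J$. Assume that the sum of the moduli of its second partial derivatives is at most $M$, where $n^2\le M\le n^C$. Let $0<\eps\le1$, and let $\mc E\subset\Omega$ be a measurable set on which $\|\nabla f\|_\infty\ge\eps$. Let $\mc E^+$ be the closed $\eps/(2M)$-neighborhood of $\mc E$ in $\Omega$. Then for $\dl>0$,
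\[
\Pb\bigl(\mc E\cap\{|f|\le\dl\}\bigr)\le n^C\dl\,\eps^{-2}\,\Pb(\mc E^+).
\]
\end{lem}

\begin{proof}
Fix $k\in J$. Cut the lines in $\Omega$ parallel to the $k$-th axis into segments of length between $\eps/(4M)$ and $\eps/(2M)$. Suppose a segment contains a point of $\mc E$ at which $|\partial f/\partial b_k|\ge\eps$. Then it lies in $\mc E^+$, and $|\partial f/\partial b_k|\ge\eps/2$ on it. So $|f|\le\dl$ on at most a fraction $16M\dl\eps^{-2}$ of the segment. Integrate over the other coordinates and sum over $k$.
\end{proof}

\subsection{Nondegenerate configurations}

We call a configuration \emph{nondegenerate} at $\bb$ if it is good, satisfies \eqref{apart}, and $|w_\al|\ge e^{-C_1m}$ for all $\al$. The constant $C_1$ is fixed by the next lemma.

\begin{lem}
\label{nondeg}
For a suitable $C_1$, a good configuration is nondegenerate with probability $1-o(1)$, uniformly in the configuration.
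\end{lem}

\begin{proof}
We apply Lemma \ref{Weg} on subsets of $\Omega_0$ to $O(n^2)$ functions of three kinds.

Let $f=\sin\frac{x_\al-b_k}2$ and $l\in J$, $l\ne k$. By \eqref{Ginv} and \eqref{dx}, we have $\partial x_\al/\partial b_l\ge c/n$. Hence $\|\nabla f\|_\infty\ge c/n$ wherever $|f|\le\tau$.

Let $f=\sin\frac{x_\al-x_\bt}2$. Denote the coordinate vectors by $\mathbf 1_\gm$. By \eqref{dx},
\[
\partial(x_\al-x_\bt)/\partial b_k=\sum_\gm A_\gm\,p_{s_\gm}(b_k-x_\gm),\qquad A=G^{-1}(\mathbf 1_\al-\mathbf 1_\bt).
\]
The row sums of $G$ are at most $Cn$, so $\|A\|_\infty\ge c/n$. By Lemma \ref{pole}, we have $\|\nabla f\|_\infty\ge C^{-m}$ at the points of $\Omega_0$ where $|f|\le\tau$. Thus the part of $\Omega_0$ where \eqref{apart} fails has probability at most $C^m\tau=o(1)$.

Let $f=w_\al$. Differentiate the equation $Gw=(p'_{s_\bt}(x_\bt))_\bt$. The matrix $G$ depends on $b_k$ through the centers and through the term $p_{s_\gm}(x_\gm-b_k)$ of $G_{\gm\gm}$. By \eqref{dx},
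\[
\frac{\partial w_\al}{\partial b_k}=\sum_\gm\Bigl(A_\gm\,p_{s_\gm}(b_k-x_\gm)-(G^{-1})_{\al\gm}\,w_\gm\,p'_{s_\gm}(b_k-x_\gm)\Bigr)
\]
with coefficients $A_\gm$ independent of $k$. By (G1) and (G2), there is a string $\gm\ne\al$ of length one with $x_\gm\in[\pi/3,2\pi/3]$. By \eqref{V}, we have $|w_\gm|\ge c/n$. Also,
\[
G^{-1}\mathbf 1_\gm=(\mathbf 1_\gm-G^{-1}v)/Z_1'(x_\gm),\qquad v_\bt=\Theta'_{s_\bt,1}(x_\bt-x_\gm)\in[c,C].
\]
So $|(G^{-1})_{\al\gm}|\ge c/n^2$ by \eqref{Ginv}. Lemma \ref{pole} gives $\|\nabla w_\al\|_\infty\ge C^{-m}$ on $\Omega_0$. Hence the part of $\Omega_0$ where some $|w_\al|<e^{-C_1m}$ has probability at most $C^me^{-C_1m}$. This is $o(1)$ for large $C_1$.
\end{proof}

\begin{prop}
\label{sep}
Let $\bb$ be spread, and let $a\ne a'$ be nondegenerate at $\bb$. Then $|g_a-g_{a'}|_\bb\ge e^{-C_2m}$.
\end{prop}

\begin{proof}
Apply Lemma \ref{pole} to $g_a-g_{a'}$ and to the string $\al$ given by Lemma \ref{rigid}. The coefficient $A_\al$ equals $\pm w_\al$.
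\end{proof}

\begin{rem}
The constant $C_2$ does not depend on $\rho$, whereas $D\ge(n/m)^m$. So at small density the bound $e^{-C_2m}$ is much larger than the mean gap of the spectrum.
\end{rem}

\section{Fourier coefficients of velocity functions}
\label{sec Four}

In this section $\bb$ is fixed, and all estimates are uniform in $\bb$.

\subsection{Classes of configurations}

For $\nu>0$, set
\begin{equation}
\label{mu}
\mu_a(\nu)=\frac{nq^{-\nu}}{2\pi}\int_0^{2\pi}g_a(u)\,e^{-i\nu u}\,du=n\sum_\al w_\al\,q^{(s_\al-1)\nu}e^{-i\nu x_\al}.
\end{equation}
We divide the good configurations into a small number of classes. On each class, $\mu_a(\nu)$ is an almost additive function of the set $S_1$.

\begin{lem}
\label{class}
The good configurations can be divided into at most $\exp(C\log^2n)$ classes, on each of which $m_1$ and $N=N_1$ are constant. For each class there are points $\xi_j\in\R/2\pi\Z$ and real numbers $\omega_j$, $j\in\Z/N$, and for each $a$ in the class there is a rotation $S(a)$ of $S_1$, with the following properties.
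\begin{enumerate}
\item[(i)] The points $\xi_j$ are in cyclic order, with consecutive distances between $c/n$ and $C/n$. We have $|\omega_j|\le C$ for all $j$, and $|\omega_j|\ge c$ for $j$ in an arc $U$ with $|U|\ge cN$.
\item[(ii)] For $\log^2n\le\nu\le n$,
\[
\mu_a(\nu)=\sum_{j\in S(a)}\omega_je^{-i\nu\xi_j}+O(n^{-10}),\qquad
\sum_{j\in\Z/N}\omega_je^{-i\nu\xi_j}=O(\nu).
\]
\item[(iii)] For any family $\mc F$ of $m_1$-element subsets of\/ $\Z/N$, at most $nD|\mc F|\big/\binom N{m_1}$ configurations of the class satisfy $S(a)\in\mc F$.
\end{enumerate}
\end{lem}

\begin{proof}
After subtracting a multiple of $2\pi$ from $Z_1$, the functions $Z_1(u)-Nu$ and $nW(u)$ lie in $\mc H$ and have norm $O(n)$. Round their Fourier coefficients with $|\nu|\le C\log n$ to precision $n^{-21}$. The result determines these functions and their derivatives on $\R$ up to $O(n^{-20})$. A class is specified by $m_1$, $N$ and the rounded coefficients. This gives the bound on the number of classes.

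Take the functions $Z_1,W$ of one member of a class. Let $\xi_j$ be the solutions of $Z_1(\xi)\in2\pi\Z$, and let $\omega_j=nW(\xi_j)/Z_1'(\xi_j)$. Then (i) follows from \eqref{V}. For any $a$ in the class, the centers of the strings of length one are within $O(n^{-20})$ of the points $\xi_j$, $j\in S(a)$, for a rotation $S(a)$ of $S_1$. The numbers $nw_\al$ are within $O(n^{-19})$ of the corresponding $\omega_j$. Longer strings contribute $O(nq^\nu)$ to \eqref{mu}. This proves the first formula in (ii).

The function $nW(u)e^{-i\nu u}/Z_1'(u)$ has total variation $O(\nu)$ on the circle. So its sum over the points $\xi_j$ differs by $O(\nu)$ from its integral with respect to $dZ_1/2\pi$. The integral is a Fourier coefficient of $nW$, and is $O(ne^{-\eta\nu/2})$. This proves the second formula. Part (iii) follows from Lemma \ref{count}, applied to the family of all rotations of members of $\mc F$.
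\end{proof}

\subsection{Almost orthogonality}

Set
\[
K=\lfloor n^{1/10}\rfloor,\qquad X_a=\bigl(\mu_a(\nu)\bigr)_{K<\nu\le2K}\in\C^K=\R^{2K}.
\]
We use the Euclidean structure on $\R^{2K}$. The vector $X_a$ has norm at most $n^2$, and its derivatives in $\bb$ are bounded by $n^C$.

\begin{prop}
\label{orth}
Let $Y\in\R^{2K}$ be a unit vector. All but at most $De^{-c\sqrt K}$ good configurations satisfy
\[
|X_a|\ge K^{1/3}\sqrt n,\qquad|\langle X_a,Y\rangle|\le K^{1/4}\sqrt n.
\]
\end{prop}

\begin{proof}
Fix a class. Let $\chi_j\in\{0,1\}$, $j\in\Z/N$, be independent with mean $m_1/N$. Let
\[
X=\Bigl(\sum_j\chi_j\,\omega_je^{-i\nu\xi_j}\Bigr)_{K<\nu\le2K}.
\]
The large sieve inequality \cite{MV} says that the matrix $(e^{-i\nu\xi_j})$, with $K$ consecutive frequencies and points at least $d$ apart, has norm at most $(K+2\pi/d)^{1/2}$. Hence the linear map $\chi\mapsto X$ has norm at most $C\sqrt n$. By Lemma \ref{class} and (G1),
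\[
|\E X|\le CK^{3/2}\le\sqrt n,\qquad\E|X|^2\ge c\rho Kn.
\]

Talagrand's inequality \cite{Ta} says that a convex $L$-Lipschitz function of $\chi$ deviates from its median by more than $s$ with probability at most $4\exp(-s^2/(16L^2))$. Apply it to $|X|$ and to $\langle X,Y\rangle$. Their medians are then within $C\sqrt n$ of $(\E|X|^2)^{1/2}$ and $\langle\E X,Y\rangle$, respectively. Therefore
\[
|X|\ge2K^{1/3}\sqrt n,\qquad|\langle X,Y\rangle|\le\tfrac12K^{1/4}\sqrt n
\]
outside an event of probability $e^{-c\sqrt K}$. Conditioning on $\sum_j\chi_j=m_1$ increases this probability by a factor of at most $N+1$. Now use parts (ii) and (iii) of Lemma \ref{class} and sum over the classes.
\end{proof}

\subsection{Configurations with close velocities}

Set $\eps_1=\exp(-n^{1/30})$.

\begin{prop}
\label{ball}
Let $\bb$ be spread and $e^{-C_2m}\le\eps\le\eps_1$. For any configuration $a$, at most $\eps^3D$ good configurations $a'$ satisfy $|g_a-g_{a'}|_\bb\le3\eps$.
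\end{prop}

\begin{proof}
Apply Lemma \ref{sample} with $L=c_1\log(1/\eps)$, where $c_1$ is small. For every $a'$ in question we get $\max_\R|g_a-g_{a'}|\le4e^{-L}$. By \eqref{mu},
\begin{equation}
\label{close}
|\mu_a(\nu)-\mu_{a'}(\nu)|\le n^{-10},\qquad0<\nu\le L/(2\eta).
\end{equation}
Fix a class, and let $\mc F$ be the family of the sets $S(a')$ for such $a'$ in this class. Set
\[
l=\lfloor c_3\log(1/\eps)\rfloor,\qquad d=\lfloor c_2N/l\rfloor,\qquad M=\lceil C_3l\rceil.
\]
We choose first $c_2$ small, then $C_3$ large, then $c_3$ small. In particular, we may assume that $l/m$ is below a small constant and that $\log^2n\le M\le\frac15\min(n,L/(2\eta))$. Call a set $A\subset U$ \emph{sparse} if it has $l$ elements and their mutual distances in $\Z/N$ exceed $d$.

\smallskip
\emph{Step 1. Every $S\in\mc F$ has at least $(cm/l)^l$ sparse subsets.}
By (G1) and (G2), we have $|S\cap U|\ge c_4m$. By (G3), at most $4dm^2/N$ ordered pairs of distinct points of $S$ are within distance $d$. So at least $c_4m/2$ points of $S\cap U$ have at most $8c_2m/(c_4l)$ other points of $S$ within distance $d$. Choose $l$ of these points one after another, keeping the distances greater than $d$. At each step at most $l+8c_2m/c_4\le c_4m/4$ points are forbidden. This gives at least $(c_4m/4)^l/l!$ sparse subsets.

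\smallskip
\emph{Step 2. A pair $(S,A)$, where $S\in\mc F$ and $A\subset S$ is sparse, is determined by $S\setminus A$.}
Suppose that $S\setminus A=S'\setminus A'$ and $A\ne A'$. By \eqref{close} and Lemma \ref{class},
\begin{equation}
\label{AA}
\sum_{j\in A}\omega_je^{-i\nu\xi_j}-\sum_{j\in A'}\omega_je^{-i\nu\xi_j}=O(n^{-10}),\qquad M\le\nu\le5M.
\end{equation}
Take $j_0\in A\setminus A'$, and let $j_1$ be a point of $A'$ nearest to $j_0$. In each of the sets $A$ and $A''=\{j_0\}\cup(A'\setminus\{j_1\})$ the mutual distances exceed $d/2$. For large $C_3$, the corresponding points $\xi_j$ are at least $10/M$ apart.

The kernel $\bigl(\sin(Mu/2)/(M\sin(u/2))\bigr)^2$ is a trigonometric polynomial of degree $M-1$, whose coefficients are nonnegative and sum to one. It is at most $\pi^2/(Mu)^2$ for $|u|\le\pi$. So the matrix of its values at the differences of points which are $10/M$ apart has unit diagonal, and its off-diagonal row sums are at most $1/2$. Inverting this matrix for $A$ and for $A''$, we get trigonometric polynomials $f_1,f_2$ of degree less than $M$ with $f_1(\xi_{j_0})=f_2(\xi_{j_0})=1$. They vanish at the other points of $A$ and of $A''$, respectively. For each of them the moduli of the coefficients sum to at most $2$.

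The function
\[
f_1(u)\,f_2(u)\,\bigl(e^{-iu}-e^{-i\xi_{j_1}}\bigr)\,e^{-3iMu}
\]
is a combination of $e^{-i\nu u}$, $M\le\nu\le5M$, and the moduli of the coefficients sum to at most $8$. It vanishes at $\xi_j$ for all $j\in A\cup A'$ except $j_0$. The same combination of the relations \eqref{AA} gives $|\omega_{j_0}|\,c/n\le Cn^{-10}$. This is a contradiction, since $j_0\in U$.

\smallskip
The two steps give
\[
|\mc F|\,(cm/l)^l\le\binom N{m_1-l}\le(2m/N)^l\binom N{m_1}.
\]
Hence $|\mc F|\big/\binom N{m_1}\le(Cl/n)^l\le(C\rho_0)^l$. The constants $C$ and $c_3$ do not depend on $\rho_0$, so the last expression is at most $\eps^4$ for small $\rho_0$. We finish by Lemma \ref{class}(iii) and the inequality $n\exp(C\log^2n)\le1/\eps$.
\end{proof}

\section{Gaussian displacements}
\label{sec Gauss}

For a multiset of size $(1+o(1))D$, adding or removing $o(D)$ points changes $\langle\varphi\rangle$ by $o(1)$, since each point affects at most $r+1$ terms. Set $\si=n^3/D$.

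\begin{lem}
\label{Gauss}
For each $n$, let $\mc R$ be a set of size $(1-o(1))D$. Let $y_a\in[-Cn,Cn]$, $a\in\mc R$, be numbers, and let $\zeta_a$, $a\in\mc R$, be centered jointly Gaussian variables with standard deviations $\si_a\in[\si,n^2\si]$. Let $M=M_n\ge1$. Assume that for each $a$ there are at most $M$ elements $a'\ne a$ with $|y_a-y_{a'}|\le n^3\si$, and that for each of them the correlation of $\zeta_a$ and $\zeta_{a'}$ has modulus at most $n^{-1/200}$.

Let $\mathbf Y=\{Y_a\}$ be random numbers such that $|Y_a-y_a-\zeta_a|\le\vartheta_n$, where $\vartheta_n=o(\si/M)$ is deterministic. Then $\E\langle\varphi\rangle_{\mathbf Y}\to\int\varphi\,ds$ for every continuous $\varphi$ on $\Sigma_r$.
\end{lem}

\begin{proof}
Remove the elements with $|\zeta_a|>\si_a\log n$. Their expected number is $o(D)$. Let $\Pi$ be the process formed by the remaining points $y_a+\zeta_a$. Its intensity is $\Lambda=\sum_af_a$, where $f_a$ is the density of $y_a+\zeta_a$ restricted to $|t-y_a|\le\si_a\log n$. The maximum and the total variation of each $f_a$ are at most $1/\si$. The function $\Lambda$ is supported in $[-Cn,Cn]$, has integral $(1-o(1))D$, has total variation at most $D/\si$, and is bounded by $(M+1)/\si$.

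Let $h=\si/\sqrt n$. Call $t$ typical if $\Lambda(t)\ge D/n^2$ and $|\Lambda(t')-\Lambda(t)|\le n^{-1/4}\Lambda(t)$ for $|t'-t|\le h$. The integral of $\Lambda$ over the other points is at most
\[
CD/n+n^{1/4}\cdot2hD/\si=o(D).
\]

Fix $j$. Let $t_0=t$ be typical, and let $t_1,\dots,t_j$ be within $h$ of $t$. The correlation function of $\Pi$ at $(t_0,\dots,t_j)$ is a sum of truncated Gaussian densities over distinct $a_0,\dots,a_j$. In a nonzero term the numbers $y_{a_i}$ are within $n^3\si$ of each other. So the correlations are at most $n^{-1/200}$, while the standardized arguments are at most $\log n$. The term therefore equals $(1+o(1))\prod_if_{a_i}(t_i)$, uniformly. Since $f_a\le1/\si\le\Lambda(t)/n$, the products with repeated indices are negligible. Hence the correlation function equals $(1+o(1))\Lambda(t)^{j+1}$.

Condition $\Pi$ to have a point at $t$. That is, choose $a$ with probability $f_a(t)/\Lambda(t)$ and condition on $y_a+\zeta_a=t$. Move $t$ to the origin and multiply by $\Lambda(t)$. Since $h\Lambda(t)\ge\sqrt n$, all correlation functions of the other points tend to $1$ uniformly on compact sets. By the method of moments, these points converge to the Poisson process of intensity one. So the $r$ gaps following $t$, multiplied by $\Lambda(t)$, converge in law to independent exponential variables. The convergence is uniform in typical $t$.

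Passing from $y_a+\zeta_a$ to $Y_a$ changes each order statistic by at most $\vartheta_n$, and $\vartheta_n\Lambda(t)=o(1)$. So the limit is unchanged. Integration with respect to $\Lambda(t)\,dt/D$ proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{sec proof}

\subsection{Neighboring eigenvalues}

Call a configuration $a$ \emph{regular} at $\bb$ if it is nondegenerate and $|X_a|\ge K^{1/3}\sqrt n$. By Lemmas \ref{good}, \ref{nondeg} and Proposition \ref{orth}, the expected number of regular configurations is $(1-o(1))D$. Let $\dl=n^3\si=n^6/D$. Two distinct regular configurations are \emph{neighbors} if $|E_a(\bb)-E_{a'}(\bb)|\le\dl$.

For $\bb\in\Omega_0$, let $\mc R(\bb)$ be the set of regular $a$ which have at most $\eps_1^{-3}$ neighbors and satisfy
\begin{equation}
\label{corr}
|\langle X_a,X_{a'}\rangle|\le2K^{1/4}\sqrt n\;|X_a|
\end{equation}
for every neighbor $a'$. For $\bb\notin\Omega_0$, let $\mc R(\bb)$ be empty.

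\begin{prop}
\label{neigh}
We have $\E|\mc R(\bb)|=(1-o(1))D$.
\end{prop}

\begin{proof}
We apply Lemma \ref{Weg} to $f=E_a-E_{a'}$ for good $a\ne a'$. By \eqref{grad}, we have $\|\nabla f\|_\infty=|g_a-g_{a'}|_\bb$. All sets $\mc E$ below lie in the part of $\Omega_0$ where $a$ and $a'$ are regular. So all points of $\mc E^+$ are spread, and $\|\nabla f\|_\infty\ge e^{-C_2m}$ on $\mc E$ by Proposition \ref{sep}.

Let $\eps=2^je^{-C_2m}\le\eps_1$ with $j\ge0$, and define $\mc E$ by $\eps\le\|\nabla f\|_\infty<2\eps$. On $\mc E^+$ we have $\|\nabla f\|_\infty\le3\eps$. By Proposition \ref{ball}, the sum of $\Pb(\mc E^+)$ over all pairs $a,a'$ is at most $\eps^3D^2$. Hence the expected number of pairs of neighbors with $\|\nabla f\|_\infty<\eps_1$ is at most
\[
\sum_\eps n^C\dl\,\eps D^2\le n^C\eps_1D=o(D).
\]

Next define $\mc E$ by $\|\nabla f\|_\infty\ge\eps_1$. The expected number of such pairs of neighbors is at most $n^C\eps_1^{-2}D$. So the expected number of configurations with more than $\eps_1^{-3}$ neighbors is $o(D)$.

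Finally, define $\mc E$ by $\|\nabla f\|_\infty\ge\eps_1$ together with the failure of \eqref{corr}. The derivatives of $X_a,X_{a'}$ are bounded by $n^C$. Hence on $\mc E^+$ we have $X_a\ne0$ and $|\langle X_a,X_{a'}\rangle|>K^{1/4}\sqrt n\,|X_a|$. By Proposition \ref{orth}, the sum of $\Pb(\mc E^+)$ over all pairs is at most $D^2e^{-c\sqrt K}$. The expected number of such pairs of neighbors is at most $n^C\eps_1^{-2}e^{-c\sqrt K}D$. This is $o(D)$, because $\sqrt K\sim n^{1/20}$ and $\log(1/\eps_1)=n^{1/30}$.
\end{proof}

\subsection{A small random change of the parameters}

Divide $\Omega$ into equal cubes with side between $D^{-1/4}$ and $2D^{-1/4}$. Suppose that a cube contains a spread point $\bb^0$, and apply Lemma \ref{sample} at $\bb^0$ with $L=(2\eta+3)K$. By the Hahn--Banach theorem, every linear functional on $\mc H$ bounded by $\max_\R|g|$ is the sum of a functional of norm at most $e^{-L}$ and a functional $g\mapsto\sum_kt_k\,g(b_k^0)$ with $\sum_k|t_k|\le e^{CK}$.

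Apply this to the real and imaginary parts of the Fourier coefficients with $K<\nu\le2K$, and multiply by $nq^{-\nu}\le ne^{2\eta K}$. We obtain a linear map $\mc T:\R^{2K}\to\R^J$, depending only on the cube, such that
\begin{equation}
\label{T}
\|\mc Tz\|_1\le e^{CK}|z|,\qquad
\Bigl|\sum_{k\in J}(\mc Tz)_k\,g_a(b_k)-\langle z,X_a\rangle\Bigr|\le e^{-K}|z|
\end{equation}
for all configurations $a$ and all $\bb$ in the cube. Here $g_a$ and $X_a$ are taken at $\bb$. Replacing the arguments $b_k^0$ by $b_k$ has caused an error of at most $e^{CK}D^{-1/4}|z|$, which is included in \eqref{T}. For the other cubes set $\mc T=0$.

Let $z$ be a standard Gaussian vector in $\R^{2K}$ independent of $\bb$, and let
\[
\bb'=\bb+\si\,\mc Tz.
\]
With probability $1-o(1)$ we have $|z|\le n$. For such $z$, each cube is translated by a vector of $\ell^1$-norm at most $n\si e^{CK}=o(D^{-1/4})$. Therefore the total variation distance between the laws of $\bb'$ and $\bb$ tends to zero. By \eqref{grad}, \eqref{T} and the Taylor formula,
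\begin{equation}
\label{Taylor}
E_a(\bb')=E_a(\bb)+\si\langle z,X_a(\bb)\rangle+O\bigl(n\si e^{-K}+\si^2e^{CK}\bigr)
\end{equation}
for $\bb\in\Omega_0$ and $|z|\le n$.

\subsection{Convergence of the expectation}

By Proposition \ref{neigh}, outside a set of $\bb$ of probability $o(1)$ we have $|\mc R(\bb)|=(1-o(1))D$, uniformly. Fix such a $\bb$. For $a\in\mc R(\bb)$, set
\[
y_a=E_a(\bb),\qquad\zeta_a=\si\langle z,X_a(\bb)\rangle.
\]
The standard deviation of $\zeta_a$ is $\si|X_a|\in[\si,n^2\si]$. By \eqref{corr} and regularity, the correlation for two neighbors has modulus at most $2K^{-1/12}\le n^{-1/200}$.

If $|z|\le n$ and $a$ is nondegenerate at $\bb'$, let $Y_a$ be the eigenvalue of $\widetilde H(\bb')$ assigned to $a$ by Proposition \ref{lift}. Otherwise let $Y_a=y_a+\zeta_a$. Since $\tau\le D^{-2}$, formula \eqref{Taylor} gives
\[
|Y_a-y_a-\zeta_a|\le\si e^{-K/2}=o(\si\eps_1^3).
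\]
So Lemma \ref{Gauss} applies with $M=\eps_1^{-3}$. It applies to every sequence of such points $\bb$. Hence, after averaging over $\bb$ as well, $\E\langle\varphi\rangle_{\mathbf Y}\to\int\varphi\,ds$.

The laws of $\bb'$ and $\bb$ are close in total variation. By Lemmas \ref{good} and \ref{nondeg}, the expected number of configurations which are not nondegenerate at $\bb'$ is therefore $o(D)$. The eigenvectors of Proposition \ref{lift} are linearly independent. So $\mathbf Y$ differs from the spectrum of $\widetilde H(\bb')$ on $V_m$ by $o(D)$ points on average. Using the closeness of the laws once more, we conclude that the spectrum $\mathbf E$ of $\widetilde H(\bb)$ on $V_m$ satisfies
\begin{equation}
\label{ann}
\E\langle\varphi\rangle_{\mathbf E}\to\int_{\Sigma_r}\varphi\,ds
\end{equation}
for all $r$ and all continuous $\varphi$.

\subsection{Convergence in probability}

Formula \eqref{ann} is a weak convergence of measures on $\Sigma_r$. So it extends to bounded Borel functions which are continuous almost everywhere. Taking $\varphi=1$ shows that the expected number of terms omitted in the definition of $\langle\varphi\rangle_{\mathbf E}$ is $o(D)$.

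Fix a continuous $\varphi$ on $\Sigma_r$, and let $\bar\varphi=\int\varphi\,ds$. For $l\ge1$, define a function on $\Sigma_{l+r-1}$ by
\[
\varphi_l(s)=\Bigl|\,\frac1l\sum_{i=1}^l\varphi\Bigl(\frac{(s_i,\dots,s_{i+r-1})}{s_i+\dots+s_{i+r-1}}\Bigr)-\bar\varphi\,\Bigr|,
\]
omitting the terms with zero denominator. Averaging over blocks of $l$ consecutive indices and applying \eqref{ann} to $\varphi_l$, we get
\[
\limsup_{n\to\infty}\E\bigl|\langle\varphi\rangle_{\mathbf E}-\bar\varphi\bigr|
\le\lim_{n\to\infty}\E\langle\varphi_l\rangle_{\mathbf E}=\int\varphi_l\,ds.
\]
The last integral is the expectation of the same expression in independent exponential variables $s_i$. It tends to zero as $l\to\infty$ by the law of large numbers. Theorem \ref{main} is proved. \qed

\end{document}
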